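# Sharp exceptional-set and Furstenberg estimates in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp bound for the dimension of the exceptional set in the Marstrand–Mattila projection theorem, for projections of every rank in every $\mathbb R^n$. This proves a conjecture of Cholak, Csörnyei, Lutz, Lutz, Mayordomo and Stull. We also solve the $(s,t)$-Furstenberg set problem for affine planes of every dimension in $\mathbb R^n$, and we obtain the sharp exceptional-set theorem for the macroscopic Hausdorff dimension of Barlow and Taylor. All three results come from one entropy inequality for incident point–plane pairs. A new projection theorem for matrices reduces that inequality to the planar theorem of Ren and Wang.

## 1. Introduction

Throughout, $n=k+m$ with $k,m\ge1$. We write $\dim$ for Hausdorff dimension (with $\dim\emptyset=0$), $\mathcal H^s_\infty$ for Hausdorff content, and $\pi_W$ for the orthogonal projection onto $W\in G(n,k)$.

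### 1.1. Projections

Call $(a,s)$ *admissible* if $0<a\le n$ and $\max\{0,a-m\}<s\le\min\{a,k\}$. For such a pair write
$$s=k-p+\gamma,\qquad a-s=q-1+\beta,\qquad \gamma\in(0,1],\quad \beta\in[0,1),$$
with integers $1\le p\le k$ and $1\le q\le m$. Define
$$S(a,s)=km-pq+\max\{0,\gamma-\beta\}.$$

**Theorem A.** *If $(a,s)$ is admissible and $A\subset\mathbb R^n$ is analytic with $\dim A=a$, then*
$$\dim\{W\in G(n,k):\dim\pi_WA<s\}\le S(a,s).$$

The classical bounds are $km-(k-s)$, due to Kaufman and Mattila [K, M], and $km-(a-s)$, due to Falconer and Peres–Schlag [F, PS]. He [He] and Gan [G1] improved them, and Gan's bounds are sharp in certain ranges. The case $n=2$ of Theorem A is Oberlin's conjecture, proved by Ren and Wang [RW] building on Orponen–Shmerkin [OS].

Cholak et al. [C+] proved the cases $k=1$ and $k=n-1$. They also showed that $S(a,s)$ cannot be lowered for any $n,k,a,s$, and they conjectured Theorem A. For example, when $k=m=a=5$ and $s=5/2$, the classical bounds give $22.5$ and the sharp value is $16$.

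### 1.2. Furstenberg sets

A set $E\subset\mathbb R^n$ is an *$(s,t)$-Furstenberg set for $m$-planes* if there is a family $\mathcal V$ of affine $m$-planes with $\dim\mathcal V\ge t$ and $\dim(E\cap V)\ge s$ for every $V\in\mathcal V$.

Let $0<s\le m$, and write $s=q-1+\sigma$ with $q$ an integer and $\sigma\in(0,1]$. If $t\le(m-q)k$, all the planes can contain one $q$-plane, so the trivial bound $\dim E\ge s$ is sharp. Every other $t\le (m+1)k$ can be written as
$$t=(m-q)k+(q+1)d+\tau,\qquad d\in\{0,\dots,k-1\},\quad \tau\in(0,q+1].$$

**Theorem B.** *The least dimension of an $(s,t)$-Furstenberg set for $m$-planes in $\mathbb R^n$ is*
$$s+d+\min\Big\{\tau,\frac{\sigma+\tau}2,1\Big\}.$$

Gan [G2] found this formula over prime fields, where he reduced both problems to dimension two. In Euclidean space, Héra [H] gave general lower bounds. The sharp bound was known:

- in the plane [RW];
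- for $s=m$, by Zahl [Z] and Gan [G3];
- for hyperplanes, by Csörnyei–Stull [CS] when $s>n-2$ and by Nie [N] in general.

Optimal bounds under additional local non-concentration hypotheses appear in [CSWZ]. Theorem B covers every codimension, including lines in $\mathbb R^3$.

### 1.3. Macroscopic dimension

Let $\mathcal S_0=B(0,1)$ and $\mathcal S_N=B(0,2^N)\setminus B(0,2^{N-1})$. Let $\nu_N^s(E)$ be the infimum of $\sum(r_i/2^N)^s$ over covers of $E\cap\mathcal S_N$ by balls of radii $r_i\ge1$. The Barlow–Taylor dimension [BT] is
$$\operatorname{Dim}E=\inf\Big\{s>0:\sum_N\nu^s_N(E)<\infty\Big\}.$$
Daw and Seuret [DS] obtained a Marstrand theorem for $\operatorname{Dim}$ in the plane, valid for almost every direction. We determine, in every dimension, how many directions can lower $\operatorname{Dim}$.

**Theorem C.** *For every admissible $(a,s)$,*
$$\sup_{E\subset\mathbb R^n,\ \operatorname{Dim}E=a}\ \dim\{W\in G(n,k):\operatorname{Dim}\pi_WE<s\}=S(a,s).$$

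### 1.4. Method and inputs

Reduction to the plane by slicing and projecting appears in [G2, C+, CS]. In intermediate codimension the difficulty is to keep non-concentration at all scales during the reduction. Two ideas overcome it.

First, directions of planes are $k\times m$ matrices. We show that if a set of matrices has codimension $pq-\theta$, then deleting $p-1$ generic rows and $q-1$ generic columns leaves codimension at most $1-\theta$ (Proposition 2.3).

Second, we work with configurations in which both the points on a plane and the planes through a point are non-concentrated. These split into planar problems, one for each remaining row (Theorem 4.1). One localization reduces the general case to this one. Localizing at an extremal scale is a standard device; see for example [Sh].

The only deep input is the following theorem. A finite family $\mathcal P$ of dyadic $\delta$-squares is a *$(\delta,t,K)$-set* if each dyadic $\rho$-square, $\delta\le\rho\le1$, contains at most $K\rho^t|\mathcal P|$ of them.

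**Theorem RW** ([RW, Theorem 4.1]). *Given $\theta\in(0,1]$, $t\in(0,2]$ and $\varepsilon>0$, there is $\varepsilon'>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a nonempty $(\delta,t,\delta^{-\varepsilon'})$-set in $[0,1]^2$. For each $Q\in\mathcal P$, let $\mathcal T(Q)$ be a $(\delta,\theta,\delta^{-\varepsilon'})$-set of squares in the intercept–slope region $[-1,1]^2$, each containing the parameters of a line that meets $Q$. If $|\mathcal T(Q)|\sim L$ for all $Q$, then*
$$\Big|\bigcup_Q\mathcal T(Q)\Big|\gtrsim_\varepsilon\delta^{-\min\{t,(t+\theta)/2,1\}+\varepsilon}L.$$

We also use Frostman's lemma and its discrete form (see [FO, Appendix A]). The latter says that any bounded set with $\mathcal H^t_\infty\ge c$ carries a finitely supported probability measure, with at most one atom in each dyadic $\delta$-cube, that gives mass $\lesssim c^{-1}\rho^t$ to balls of radius $\rho\ge\delta$.

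Implicit constants may depend on the dimensions, on fixed exponents and on fixed bounded regions. Random unit vectors are uniformly distributed, and all families of functions are jointly measurable.

## 2. A projection theorem for matrices

For $R\ge2$, call $f\in L^2(\mathbb R)$ an *$R$-wave* if $|f|\le1$ and $\hat f$ is supported in $\{R/4\le|\xi|\le4R\}$. The first lemma is standard smoothing for the Radon transform.

**Lemma 2.1.** *Let $f_v$, $v\in S^{d-1}$, be $R$-waves, and put $F(w)=\mathbb E_vf_v(w\cdot v)$. Then*
$$\int_{\mathbb R^d}|F|^2\lesssim R^{1-d}\,\mathbb E\|f_v\|_2^2,\tag{2.1}$$
$$\int_{B(w_0,\rho)}|F|^2\lesssim\rho R^{1-d}\qquad(\rho\ge1/R).\tag{2.2}$$

*Proof.* Polar coordinates and Plancherel's theorem give, for any family $f_v$,
$$\int|\mathbb E_vf_v(w\cdot v)|^2dw\lesssim\mathbb E_v\int|\hat f_v(\xi)|^2|\xi|^{1-d}d\xi.\tag{2.3}$$
This proves (2.1).

For (2.2), use the Fourier support to write $f_v=R^{-d}\psi_v^{(d)}$ with $\|\psi_v^{(i)}\|_\infty\lesssim R^i$. Let $\chi$ be a smooth compactly supported function equal to $1$ on $[-2,2]$, and put $\Psi_v(t)=\chi((t-w_0\cdot v)/\rho)\psi_v(t)$. Replacing $f_v$ by $R^{-d}\Psi_v^{(d)}$ does not change $F$ on the ball. Now apply (2.3), using
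$$\|\Psi_v^{(i)}\|_2^2\lesssim\rho R^{2i},\qquad R^{-2d}|\xi|^{d+1}\le R^{1-d}(1+|\xi/R|^{2d}).\qquad\square$$

The next lemma gets the same gain in $\mathbb R^{p\times q}$ from rank-one directions alone, at the price of a larger Lebesgue exponent.

**Lemma 2.2.** *There is $\kappa=\kappa(p,q)\ge2$ with the following property. Let $f_{u,v}$ be $R$-waves indexed by $u\in S^{p-1}$ and $v\in S^{q-1}$. For $B\in\mathbb R^{p\times q}$ put $T(B)=\mathbb E_{u,v}f_{u,v}(u\cdot Bv)$. Then*
$$\int_{|B|\le1}|T|^\kappa\lesssim R^{1-pq}(\log R)^p\,\mathbb E\|f_{u,v}\|_2^2.$$

*Proof.* If $p=1$ or $q=1$, use (2.1). Assume $p,q\ge2$, fix $0<\lambda<1$, and let $E_\lambda=\{|B|\le1:|T(B)|>\lambda\}$. Define
$$F_u(w)=\mathbb E_vf_{u,v}(w\cdot v),\qquad F'_v(w')=\mathbb E_uf_{u,v}(u\cdot w'),$$
so that $T(B)=\mathbb E_uF_u(B^Tu)=\mathbb E_vF_v'(Bv)$. Put
$$Z_u=\{w\in\mathbb R^q:|w|\le1,\ |F_u(w)|>\lambda/2\},\qquad Z_v'=\{w'\in\mathbb R^p:|F_v'(w')|>\lambda/2\}.$$
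By (2.1),
$$\mathbb E_v|Z_v'|\lesssim\lambda^{-2}R^{1-p}\,\mathbb E\|f_{u,v}\|_2^2.\tag{2.4}$$
By (2.2), $|Z_u\cap B(w,\rho)|\lesssim\lambda^{-2}\rho R^{1-q}$ for $\rho\ge1/R$. Let $\Sigma_{u,v}(t)$ be the $(q-1)$-dimensional volume of $\{w\in Z_u:w\cdot v=t\}$. Rotation invariance and a dyadic decomposition give, for $|w|\le1$,
$$\mathbb E_v\Sigma_{u,v}(w\cdot v)=c_q\int_{Z_u}\frac{d\tilde w}{|w-\tilde w|}\le L:=C\lambda^{-2}R^{1-q}\log R.\tag{2.5}$$

Choose $u_1,\dots,u_p,v$ independently. Let $U$ be the matrix with rows $u_i$, and let $\alpha=(\lambda/2)^{p+1}$. For fixed $B\in E_\lambda$ consider three conditions:

1. $Bv\in Z_v'$, and $B^Tu_i\in Z_{u_i}$ for all $i$.
2. $\Sigma_{u_i,v}(u_i\cdot Bv)\le4pL/\alpha$ for all $i$.
3. $|\det U|\ge c\alpha^p$.

Since $|F_u|,|F_v'|\le1$, the first holds with probability at least $\alpha$. By (2.5), the second fails with probability at most $\alpha/4$. For small $c$ the same is true of the third: $|\det U|$ is the product of the distances from each row to the span of the earlier rows, and each distance is less than $\varepsilon$ with probability $O(\varepsilon)$. So all three hold with probability at least $\alpha/2$.

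Now fix $U$ and $v$, and estimate the measure of the set of $B$ satisfying all three. The substitution $w_i=B^Tu_i$ has Jacobian $|\det U|^q$. The vector $(w_i\cdot v)_i=UBv$ lies in $UZ_v'$, which has measure at most $|Z_v'|$. Given this vector, each $w_i$ ranges over a section of volume at most $4pL/\alpha$. Fubini's theorem and (2.4) therefore give
$$|E_\lambda|\le\frac2\alpha(c\alpha^p)^{-q}\Big(\frac{4pL}\alpha\Big)^p\mathbb E|Z_v'|\lesssim\lambda^{-C}R^{1-pq}(\log R)^p\,\mathbb E\|f_{u,v}\|_2^2,$$
with $C=C(p,q)$. Since $|T|\le1$, any $\kappa>C$ works. $\square$

The group $G=O(k)\times O(m)$ acts on $\mathbb R^{k\times m}$ by $(O,O')M=OMO'^T$. Given $p\le k$ and $q\le m$, define the *corner*
$$X(M)=(M_{ij})_{i\ge p,\ j\ge q}\in\mathbb R^D,\qquad D=(k-p+1)(m-q+1).$$

**Proposition 2.3.** *Let $\theta\in(0,1]$ and $K\ge1$, and let $\rho\le1/2$ be dyadic. Let $\mu$ be a measure of mass at most $1$ on a fixed bounded subset of $\mathbb R^{k\times m}$. Suppose that balls of radius $\rho'\in[\rho,1]$ have mass at most $K\rho'^{\,km-pq+\theta}$. For $g\in G$ let $S_g\subset\mathbb R^D$ be a union of dyadic $\rho$-cubes, depending measurably on $g$, with $|S_g|\le\alpha$. Then, for Haar-random $g$,*
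$$\mathbb E_g\,\mu\{M:X(gM)\in S_g\}\lesssim(\log 1/\rho)^C(K\alpha\rho^{\theta-1})^{1/\kappa}.$$

*Proof.* Take a Schwartz function $\phi\ge0$ with compact Fourier support and $\phi\ge1$ on $[-1,1]^D$. The convolution of $1_{S_g}$ with $\rho^{-D}\phi(\cdot/\rho)$ majorizes $1_{S_g}$. It is $O(1)$, has integral $O(\alpha)$, and has frequencies $O(1/\rho)$.

Split it by smooth Fourier multipliers independent of $g$. One piece has frequencies $O(1)$; it is uniformly $O(\min\{1,\alpha\})$, which is acceptable. Each of the other $O(\log1/\rho)$ pieces $f_g$ has Fourier support in a set
$$\{\Theta:|\Theta|\lesssim R,\ R/4\le|\Theta_{ij}|\le4R\},\qquad2\le R\lesssim1/\rho,$$
and satisfies $|f_g|\lesssim1$ and $\|f_g\|_2^2\lesssim\alpha$.

Fix such a piece, normalized so that $|f_g|\le1$. Permutations of the rows and columns of the corner can be absorbed in Haar measure, so we may assume $(i,j)=(p,q)$. Put $T(M)=\mathbb E_gf_g(X(gM))$.

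Write a matrix as $(B,Y)$, where $B$ is its upper left $p\times q$ block and $Y$ consists of all other entries. The block meets the corner only in the entry $(p,q)$. Let $o$ be Haar-random in the subgroup $O(p)\times O(q)$ acting on the first $p$ rows and first $q$ columns. Then
$$X(o(B,Y))=(u\cdot Bv,\ L_oY),$$
where $u,v$ are independent random unit vectors and $L_o$ is an orthogonal map followed by a coordinate projection. Since $og$ is Haar-random,
$$T(M)=\mathbb E_gT_g(gM),\qquad T_g(B,Y)=\mathbb E_of_{og}(u\cdot Bv,L_oY).$$

For fixed $g$ and $Y$, apply Lemma 2.2 to the $R$-waves $t\mapsto\mathbb E_o[f_{og}(t,L_oY)\mid u,v]$. Integrate over $|Y|\le1$, and then use Jensen's inequality in $g$. The result is
$$\int_{|M|\le1}|T|^\kappa\lesssim R^{1-pq}(\log R)^p\alpha.$$
Translating the $f_g$ gives the same bound on every unit ball.

The function $T$ is bounded and has frequencies $O(R)$. Hence $|T|^\kappa\lesssim|T|^\kappa*|\psi_R|$, where $\psi_R$ is an even, $L^1$-normalized Schwartz kernel at scale $1/R$. The hypothesis on $\mu$ gives
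$$\mu*|\psi_R|(M)\lesssim KR^{pq-\theta}(1+|M|)^{-km-1}.$$
Summing over unit balls, $\int|T|^\kappa d\mu\lesssim KR^{1-\theta}(\log R)^p\alpha$. Apply Hölder's inequality and sum over the pieces. $\square$

## 3. Entropy

### 3.1. Regular systems

The following language handles the pigeonholing. It plays the role that Kolmogorov complexity plays in [CS].

A *system* consists of a sequence of dyadic scales $\delta\to0$ and, for each $\delta$, finitely many jointly distributed random vectors, bounded uniformly in $\delta$. "Whp" means with probability tending to $1$. Terms $o(1)$ involving random quantities tend to $0$ in probability.

For a random vector $Z$ and $r\in[0,1]$, let $[Z]_r$ be the dyadic cube containing $Z$ whose side lies in $[\delta^r,2\delta^r)$. Write $[Z]=[Z]_1$. A *label* is a finite tuple of such cubes. The *information* of a label $\xi$ is the random variable
$$\iota(\xi)=\frac{\log\mathbb P(\xi)}{\log\delta},$$
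where $\mathbb P(\xi)$ is the probability of the value that $\xi$ takes. Put $\iota(\xi\mid\zeta)=\iota(\xi,\zeta)-\iota(\zeta)$. If $\xi$ has at most $\delta^{-c}$ possible values given $\zeta$, then
$$\mathbb P\big(\iota(\xi\mid\zeta)>c+\varepsilon\big)\le\delta^\varepsilon.\tag{3.1}$$

The system is *regular* if each $\iota(\xi)$ converges in probability to a constant $h(\xi)$. By (3.1) and monotonicity in $r$, it suffices to check rational $r$. Also by (3.1), $h(\xi)$ is the limit of the Shannon entropy of $\xi$ divided by $\log(1/\delta)$.

Consequently the conditional entropy $h(\cdot\mid\cdot)$ and the mutual information $I(\cdot:\cdot\mid\cdot)$ satisfy the chain rule and Shannon's inequalities. We say that $\zeta$ *determines* $\xi$ if it leaves $O(1)$ possible values for $\xi$; then $h(\xi\mid\zeta)=0$. The functions $r\mapsto h([Z]_r\mid\zeta)$ are Lipschitz and vanish at $0$.

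We use three operations.

**Regularization.** Every system becomes regular after passing to a subsequence and conditioning on events of probability $\delta^{o(1)}$. Any countably many linear inequalities among informations that held up to $o(1)$ then hold for $h$.

To see this, list the labels with rational parameters. List also the whp events expressing the given inequalities and the bounds from (3.1). Let $J\to\infty$ slowly. Intersect the first $J$ events, round the first $J$ informations to multiples of $1/J$, and condition on the likeliest outcome. Along a diagonal subsequence the rounded values converge. Conditioning increases each $\mathbb P(\xi)$ by a factor of at most $\delta^{-o(1)}$. The values whose probability drops below $\delta^\varepsilon$ times the old one have total new probability at most $\delta^\varepsilon$. So each information changes by $o(1)$, as required.

In particular, we may adjoin new vectors to a regular system and regularize again without changing existing entropies. We do so without comment.

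**Conditioning.** Given a label $\zeta$ in a regular system, we can fix a value of $\zeta$ for each $\delta$ so that the conditioned system is regular with entropy $h(\cdot\mid\zeta)$. This follows from Markov's inequality and a diagonal argument.

**Change of scale.** For $0<r\le1$, replacing $\delta$ by a dyadic number comparable to $\delta^r$ preserves regularity and divides entropies by $r$.

We also need one observation.

**(F)** Suppose $\iota([Z]_r\mid\zeta)\ge tr-o(1)$ for each $r$. Then there is a whp event $\Omega$ such that each measure $\mathbb P(Z\in\cdot,\ \Omega\mid\zeta)$ gives mass at most $\delta^{-o(1)}\rho^t$ to every ball of radius $\rho\in[\delta,1]$.

Indeed, let $\Omega$ be the event that the inequality holds, with a slowly vanishing error, on a slowly refining grid of values of $r$.

### 3.2. One entry given the rest of its corner

Let $X^\circ_{pq}(M)$ consist of the entries $M_{ij}$ with $i\ge p$, $j\ge q$ and $(i,j)\ne(p,q)$.

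**Lemma 3.1.** *In a regular system, let $M$ be a random $k\times m$ matrix and $\zeta$ a label. Suppose that $\theta\in(0,1]$ and*
$$h([M]_r\mid\zeta)\ge(km-pq+\theta)r\qquad(0\le r\le1).$$
*Let $g\in G$ be Haar-random and independent of the system, and compute informations with $g$ fixed. Then, for each $r$,*
$$\iota\big([(gM)_{pq}]_r\ \big|\ \zeta,[X_{pq}^\circ(gM)]\big)\ge\theta r-o(1).$$

*Proof.* Fix $r\in(0,1]$ and $\varepsilon>0$, and let $\rho\sim\delta^r$ be the corresponding side length.

*Step 1.* Given $g$ and $\zeta$, consider the $\rho$-cubes in which $X(gM)$ lies with conditional probability greater than $\delta^{-\varepsilon}\rho^{D-1+\theta}$. Their union has measure at most $\delta^\varepsilon\rho^{1-\theta}$. By (F) and Proposition 2.3, $X(gM)$ avoids this union whp. Hence, for each $r$,
$$\iota([X(gM)]_r\mid\zeta)\ge(D-1+\theta)r-o(1).$$

*Step 2.* Apply (F) again, with $g$ as an additional parameter. After discarding an event of probability $o(1)$, the law $\nu$ of $X(gM)$ given $(g,\zeta)$ gives mass at most $\delta^{-o(1)}\rho'^{\,D-1+\theta}$ to balls of radius $\rho'\ge\delta$. Therefore
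$$\int_{|\Theta|\le R}|\hat\nu|^2\lesssim\delta^{-o(1)}R^{1-\theta}\qquad(1\le R\lesssim1/\delta).\tag{3.2}$$

Let $g'$ be independent and Haar-random in $O(k-p+1)\times O(m-q+1)\subset G$, acting on the rows and columns of the corner. Then $X(g'gM)=g'X(gM)$, and $g'g$ is Haar-random. So it suffices to prove the conclusion for $g'g$.

For a nonzero corner matrix $\Theta$ we have $(g'\Theta)_{pq}=u\cdot\Theta v$, with $u,v$ independent random unit vectors. Since $\mathbb P(|\Theta v|\le\lambda|\Theta|)\lesssim\lambda$, conditioning on $v$ gives
$$\mathbb P(|u\cdot\Theta v|\le\lambda|\Theta|)\lesssim\lambda\log(2/\lambda)\qquad(0<\lambda\le1).\tag{3.3}$$

Partition $\mathbb R^D$ into dyadic boxes $Q$ with side $\rho$ in the entry $(p,q)$ and side $\delta$ in the others. Majorize the indicator of $Q-Q$ by a Schwartz function with Fourier support in a dual box. Plancherel's theorem, (3.2) and (3.3) give
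$$\begin{aligned}\mathbb E_{g'}\sum_Q(g'\nu)(Q)^2&\lesssim\delta^{D-1}\rho\int_{|\Theta|\lesssim1/\delta}|\hat\nu(\Theta)|^2\,\mathbb P\big(|u\cdot\Theta v|\lesssim1/\rho\big)\,d\Theta\\&\lesssim\delta^{D-1-o(1)}\rho\sum_{\substack{R\text{ dyadic}\\1\le R\lesssim1/\delta}}R^{1-\theta}\min\Big\{1,\frac1{\rho R}\Big\}\\&\lesssim\delta^{D-1-o(1)}\rho^\theta.\end{aligned}$$

At most $\delta^{1-D+\varepsilon}\rho^{-\theta}$ boxes have probability greater than $\delta^{D-1-\varepsilon}\rho^\theta$ under the full conditional law of $X(g'gM)$. By Cauchy–Schwarz, their expected $g'\nu$-mass is at most $\delta^{\varepsilon/2-o(1)}$.

Thus the box containing $X(g'gM)$ has information at least $D-1+\theta r-o(1)$ given $\zeta$. By (3.1), its $D-1$ short sides have information at most $D-1+o(1)$ given $\zeta$. Subtracting proves the lemma. $\square$

## 4. The incidence inequality

An *incidence system* is a regular system containing $x,b\in\mathbb R^k$, $y\in\mathbb R^m$ and $M\in\mathbb R^{k\times m}$ with
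$$x=b+My.$$
We regard $z=(x,y)$ as a point on the plane $V=(b,M)$. Note that $[y]_r$ and $[V]$ determine $[z]_r$, while $[M]_r$ and $[z]$ determine $[V]_r$.

Fix $1\le p\le k$, $1\le q\le m$ and $\sigma,\theta\in(0,1]$. Put
$$\eta=q-1+\sigma,\qquad\omega=km-pq+\theta,\qquad s_0=k-p+\min\{1,\sigma+\theta\}.\tag{4.1}$$
Consider the two hypotheses
$$h([y]_r\mid[V])\ge\eta r\qquad(0\le r\le1),\tag{P}$$
$$h([M]_r\mid[z])\ge\omega r\qquad(0\le r\le1).\tag{D}$$

**Theorem 4.1.** *If (P) and (D) hold, then $I([z]:[V])\ge s_0$.*

*Proof when $k=m=1$.* Here $\eta=\sigma$ and $\omega=\theta$. After a fixed affine change of variables, assume $z\in[0,1)^2$ and $V\in[-1,1)^2$. Put
$$t=\inf_{0<r\le1}\frac{h([z]_r)}r\in[\sigma,2],\qquad\varphi=\min\Big\{t,\frac{t+\theta}2,1\Big\}.$$

We first show that $I([z]:[V])\ge\varphi$. Choose a whp event $\Omega$ on which $\iota([z]_r)$, $\iota([V]_r\mid[z])$ and $\iota([V])$ are within $o(1)$ of their limits, uniformly in $r$. Let $\mathcal P$ consist of the squares $Q$ with $\mathbb P(\Omega\mid[z]=Q)\ge1/2$. Let $\mathcal T(Q)$ consist of the values of $[V]$ on $\Omega\cap\{[z]=Q\}$.

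The squares in $\mathcal P$ have total probability $1-o(1)$, and each has probability $\delta^{h([z])+o(1)}$. Their ancestors of side $\rho$ have probability at most $\delta^{-o(1)}\rho^t$. So $\mathcal P$ is a $(\delta,t,\delta^{-o(1)})$-set. In the same way, (D) shows that $\mathcal T(Q)$ is a $(\delta,\theta,\delta^{-o(1)})$-set of cardinality $\delta^{-h([V]\mid[z])+o(1)}$. The union of the $\mathcal T(Q)$ has at most $\delta^{-h([V])-o(1)}$ members.

Pigeonhole so that the $|\mathcal T(Q)|$ are comparable, at a logarithmic cost. Theorem RW then gives $h([V])\ge\varphi+h([V]\mid[z])$, which is the claim.

The same argument applies at scale $\delta^r$ with the same $t$ and $\theta$, because conditioning on $[z]_r$ in place of $[z]$ can only increase entropy. Hence $I([z]_r:[V]_r)\ge\varphi r$. By (P),
$$h([z]_r)=I([z]_r:[V]_r)+h([z]_r\mid[V]_r)\ge(\varphi+\sigma)r.$$
Thus $t\ge\varphi+\sigma$, and in particular $\varphi\neq t$. If $\varphi<1$, then $2\varphi=t+\theta\ge\varphi+\sigma+\theta$. So $\varphi\ge\min\{1,\sigma+\theta\}$ in all cases.

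*Proof in general.* Put $\theta_p=\theta$, and $\theta_i=1$ for $p<i\le k$. Since $km-iq+\theta_i\le\omega$, Lemma 3.1 applies to $M$ at each position $(i,q)$, $i\ge p$, with exponent $\theta_i$ and $\zeta=[z]$.

The lemma also applies to the $1\times m$ matrix $(y_m,\dots,y_1)$ at position $(1,m-q+1)$, with exponent $\sigma$ and $\zeta=[V]$. Its hypothesis in that case is exactly (P).

By Markov's inequality and a diagonal argument, we can fix $g=(O,O')$ for each $\delta$ so that all these conclusions hold for all rational $r$. Replace $(x,y,b,M)$ by $(Ox,O'y,Ob,OMO'^T)$ and regularize. The incidence relation and $I([z]:[V])$ are unchanged. With $Y=[(y_1,\dots,y_{q-1})]$, we now have, for all $r$,
$$h([y_q]_r\mid[V],Y)\ge\sigma r,\tag{4.2}$$
$$h\big([M_{iq}]_r\mid[z],[X^\circ_{iq}(M)]\big)\ge\theta_ir\qquad(p\le i\le k).\tag{4.3}$$

For $p\le i\le k$ define
$$b_i'=b_i+\sum_{j<q}M_{ij}y_j,\qquad x_i'=x_i-\sum_{j>q}M_{ij}y_j.$$
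Then $x_i'=b_i'+M_{iq}y_q$. So $z^i=(x_i',y_q)$ is a point on the planar line $V^i=(b_i',M_{iq})$. Introduce the labels
$$R_i=\big([V^i],[(M_{ij})_{j>q}]\big),\qquad C_i=\big(Y,R_{i+1},\dots,R_k,[(M_{ij})_{j>q}]\big).$$

The pair $([V],Y)$ determines $([V^i],C_i)$. So (4.2) gives
$$h([y_q]_r\mid[V^i],C_i)\ge\sigma r.$$
The pair $([z],[X_{iq}^\circ(M)])$ determines $([z^i],C_i)$, because $b_l'=x_l-\sum_{j\ge q}M_{lj}y_j$ for $l>i$. So (4.3) gives
$$h([M_{iq}]_r\mid[z^i],C_i)\ge\theta_ir.$$
Conditioning on $C_i$ and applying the planar case, we obtain
$$I([z^i]:[V^i]\mid C_i)\ge\min\{1,\sigma+\theta_i\}.$$

Finally, $[z]$ determines $Y$, the pair $([V],Y)$ determines every $R_i$, and the pair $([z],C_i)$ determines $[z^i]$. The chain rule gives
$$\begin{aligned}I([z]:[V])&\ge I([z]:R_p,\dots,R_k\mid Y)\\&=\sum_{i=p}^kI([z]:R_i\mid Y,R_{i+1},\dots,R_k)\\&\ge\sum_{i=p}^kI([z^i]:[V^i]\mid C_i)\ \ge\ s_0.\qquad\square\end{aligned}$$

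Either hypothesis can be exchanged for an unconditional one.

**Proposition 4.2.** *The following hold in any incidence system.*

*(a) If (P) holds and $h([V]_r)\ge tr$ for all $r$, then $I([z]:[V])\ge\min\{t-\omega,s_0\}$.*

*(b) If (D) holds and $h([z]_r)\ge ar$ for all $r$, then $I([z]:[V])\ge\min\{a-\eta,s_0\}$.*

*Proof.* (a) Let $r_0\in[0,1]$ minimize $h([V]_r\mid[z])-\omega r$, and put $\zeta=[V]_{r_0}$. The minimum is at most $0$, so
$$I([z]:\zeta)\ge(t-\omega)r_0.$$
If $r_0=1$ we are done. Otherwise minimality gives
$$h([M]_{r_0+r}\mid[z],\zeta)\ge\omega r\qquad(0\le r\le1-r_0).\tag{4.4}$$

Let $(b^0,M^0)$ be the centre of the cube $\zeta$, and $\rho$ its side. Set
$$V'=\Big(\frac{b-b^0}\rho,\frac{M-M^0}\rho\Big),\qquad z'=\Big(\frac{x-b^0-M^0y}\rho,\ y\Big).$$
These are bounded and incident. Given $\zeta$, the label $[z]$ determines $[z']_{1-r_0}$, and $[V]$ determines $[V']_{1-r_0}$.

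Condition on $\zeta$ and pass to scale $\delta^{1-r_0}$. The system $(z',V')$ inherits (P), and it satisfies (D) by (4.4). Theorem 4.1 yields
$$I([z]:[V]\mid\zeta)\ge I([z']_{1-r_0}:[V']_{1-r_0}\mid\zeta)\ge s_0(1-r_0).$$
Adding $I([z]:\zeta)$ proves (a).

(b) Let $r_0$ minimize $h([z]_r\mid[V])-\eta r$, and put $\zeta=[z]_{r_0}$. As before,
$$I(\zeta:[V])\ge(a-\eta)r_0,\qquad h([y]_{r_0+r}\mid[V],\zeta)\ge\eta r,$$
and we may assume $r_0<1$. With $z^0=(x^0,y^0)$ the centre of $\zeta$ and $\rho$ its side, set
$$z'=\frac{z-z^0}\rho,\qquad V'=\Big(\frac{b+My^0-x^0}\rho,\ M\Big).$$
These are bounded and incident. Again, given $\zeta$, the labels $[z]$ and $[V]$ determine $[z']_{1-r_0}$ and $[V']_{1-r_0}$ respectively. So the conditioned system satisfies (P) and (D) at scale $\delta^{1-r_0}$. Hence $I([z]:[V]\mid\zeta)\ge s_0(1-r_0)$. Adding $I(\zeta:[V])$ proves (b). $\square$

## 5. Proof of Theorem B

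**Lower bound.** Let $E$ be an $(s,t)$-Furstenberg set with family $\mathcal V$. Fix $0<\sigma'<\sigma$ and $0<\tau'<\tau$, and let $s',t'$ be the corresponding values of $s,t$.

By countable subadditivity, after rotating and passing to a subfamily, we may assume the following for some $c,K>0$. The planes are graphs $x=b+My$ with $(b,M)$ bounded, $\mathcal H^{t'}_\infty(\mathcal V)\ge c$, and for every plane in $\mathcal V$,
$$\mathcal H_\infty^{s'}\{y:|y|\le K,\ (b+My,y)\in E\}\ge c.$$

Let $\alpha>\dim E$. Cover $E$ by arbitrarily small dyadic cubes with $\sum(\text{side})^\alpha\le1$. Let $E_N$ be the union of those of side $2^{-N}$; there are at most $2^{N\alpha}$ of them. Pigeonholing twice gives an $N$ and a subfamily of $t'$-content $\gtrsim N^{-2}$, each of whose planes meets $E_N\cap\{|y|\le K\}$ in $s'$-content $\gtrsim N^{-2}$. Such $N$ can be found arbitrarily large.

Put $\delta=2^{-N}$. Using the discrete Frostman lemma, choose a random $V$ in the subfamily and then a random $z\in V\cap E_N$ with $|y|\le K$. Regularization gives an incidence system with
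$$h([V]_r)\ge t'r,\qquad h([y]_r\mid[V])\ge s'r,\qquad h([z])\le\alpha.$$

Take $p=k-d$ and any $\theta\in(0,1]$. Then $t'-\omega=d+\tau'-\theta$. Proposition 4.2(a) gives
$$\alpha\ge h([z]\mid[V])+I([z]:[V])\ge s'+d+\min\{\tau'-\theta,\ \sigma'+\theta,\ 1\}.$$
If $\tau'>\sigma'$, choose $\theta=\min\{1,(\tau'-\sigma')/2\}$. Otherwise let $\theta\to0$. In both cases
$$\alpha\ge s'+d+\min\{\tau',(\sigma'+\tau')/2,1\}.$$
Now let $\alpha\downarrow\dim E$, $\sigma'\uparrow\sigma$ and $\tau'\uparrow\tau$.

**Sharpness.** The examples are the Euclidean versions of those in [G2]. We first build a set for $q$-planes in $\mathbb R^{q+1+d}$.

If $\tau\le2$, take a planar $(\sigma,\tau)$-Furstenberg set $E_0$ of dimension $\sigma+\min\{\tau,(\sigma+\tau)/2,1\}$. Such sets are well known [W, RW]. Put $E=E_0\times\mathbb R^{q-1+d}$. Use all $q$-planes whose projection to $\mathbb R^2$ is a line of the planar family. Each line contributes a smooth family of dimension $(q+1)d$.

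If $\tau>2$, put $E=E_1\times\mathbb R^{q+d}$, where $E_1\subset\mathbb R$ has dimension $\sigma$. Use all $q$-planes on which the first coordinate is nonconstant. They form a family of dimension $(q+1)(d+1)$.

In both cases $E$ has the dimension stated in the theorem. The family has dimension at least $(q+1)d+\tau$, and each member meets $E$ in dimension at least $s$.

Now embed $\mathbb R^{q+1+d}\subset\mathbb R^{q+k}\subset\mathbb R^n$. Take all $m$-planes that meet $\mathbb R^{q+k}$ transversally in a member of this family. Transversal intersection is a submersion with fibres of dimension $(m-q)k$, so the new family has dimension at least $t$. $\square$

## 6. Proof of Theorem A

We prove a uniform statement, which will also give Theorem C.

**Proposition 6.1.** *Let $(a,s)$ be admissible, $t>S(a,s)$ and $0<s'<s$. There is $a'\in(0,a)$ with the following property. For every $\varepsilon>0$ there is $c>0$ such that every compact $A\subset\overline B(0,2)$ satisfies*
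$$\mathcal H_\infty^t\big\{W:\mathcal H_\infty^{s'}(\pi_WA)<c\,\mathcal H^{a'}_\infty(A)\big\}\le\varepsilon.$$

*Proof.* Take $p,q,\gamma,\beta$ from the definition of $S(a,s)$, and put $\theta=\min\{1,t-km+pq\}$. Then $\theta>0$ and $\theta\ge\gamma-\beta$. Choose $\sigma\in(\beta,1]$ close to $\beta$, and $a''<a'<a$ close to $a$. In the notation (4.1), we then have
$$\omega\le t,\qquad s_0\ge s>s',\qquad a''-\eta>s'.$$

Cover $G(n,k)$ by finitely many rotated charts in which $W^\perp=\{x=My\}$ with $M$ bounded. In such a chart, $\pi_W$ differs from $\pi_M(x,y)=x-My$ by a linear isomorphism of bounded distortion. It suffices to work with $\pi_M$ and to bound the $\omega$-content of the exceptional matrices.

*Step 1: one scale.* Fix $K$. Let $\mu$ be a probability measure on $B(0,K)$ giving mass at most $K\rho^{a''}$ to every ball of radius $\rho$. Let $\mathcal B_N(\mu)$ be the set of $M$ in the chart for which some union $U_M$ of at most $2^{Ns'}$ dyadic $2^{-N}$-cubes satisfies $\mu(\pi_M^{-1}U_M)\ge N^{-2}$. We claim that
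$$\mathcal H^\omega_\infty(\mathcal B_N(\mu))\le N^{-2}\qquad(N\ge N_0),\tag{6.1}$$
where $N_0$ does not depend on $\mu$.

Suppose this fails along a sequence of scales $\delta=2^{-N}$ and measures $\mu$. Choose $M$ according to a discrete Frostman measure $\nu$ on $\mathcal B_N(\mu)$. Choose $z$ according to $\mu$ conditioned on $\pi_M^{-1}U_M$. Put $b=\pi_Mz$, so that $x=b+My$.

The law of $(M,z)$ is at most $N^2\,\nu\otimes\mu$. For each fixed $\lambda>0$, we have $\mathbb P([z])\ge\delta^\lambda\mu([z])$ with probability at least $1-\delta^\lambda$. Hence
$$\iota([z]_r)\ge a''r-o(1),\qquad\iota([M]_r\mid[z])\ge\iota([M]_r)-o(1)\ge\omega r-o(1).$$
Since $\nu$ has at most one atom in each $\delta$-cube, (3.1) also gives $\iota([b]\mid[M])\le s'+o(1)$.

After regularization, (D) holds, $h([z]_r)\ge a''r$, and $I([z]:[M])=0$. Therefore
$$I([z]:[V])=I([z]:[b]\mid[M])\le s'.$$
This contradicts Proposition 4.2(b), so (6.1) holds.

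*Step 2: all scales.* Choose $N_1\ge N_0$ with $\sum_{N\ge N_1}N^{-2}<\min\{\varepsilon,1\}$. Suppose $\pi_M(\operatorname{spt}\mu)$ has a dyadic cover with $\sum(\text{side})^{s'}<2^{-N_1s'}$. Every cube then has side $2^{-N}$ with $N\ge N_1$, and there are at most $2^{Ns'}$ cubes of that side. For some $N$ these cubes carry projected mass at least $N^{-2}$, so $M\in\mathcal B_N(\mu)$.

By (6.1), there is therefore $c_1>0$, independent of $\mu$, such that
$$\mathcal H_\infty^{s'}(\pi_M\operatorname{spt}\mu)\ge c_1\tag{6.2}$$
outside a set of matrices of $\omega$-content at most $\varepsilon$.

*Step 3: linear dependence on $A$.* We use random translations, as in Stein's maximal principle [St]. Assume $\mathcal H^{a'}_\infty(A)>0$. Frostman's lemma gives a measure on $A$ of mass $w\sim\mathcal H_\infty^{a'}(A)\lesssim1$ that gives mass at most $\rho^{a'}$ to balls of radius $\rho$. Its $a''$-energy is $O(w)$.

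Add $L=\lceil1/w\rceil$ translates of this measure by independent uniform vectors in the unit ball. The sum has mass comparable to $1$ and expected $a''$-energy $O(Lw+L^2w^2)=O(1)$. Fix an outcome with bounded energy. Restrict to a set of at least half the mass on which the potential is bounded, and normalize.

The result is a measure $\mu$ as in Step 1, with $K$ independent of $A$, supported on $L$ translates of $A$. Whenever (6.2) holds, subadditivity gives $\mathcal H_\infty^{s'}(\pi_MA)\ge c_1/L\gtrsim c_1w$. $\square$

*Proof of Theorem A.* Fix $t>S(a,s)$ and $0<s'<s$, and take $a'$ from Proposition 6.1. After a translation, the analytic set $A$ has a compact subset in $\overline B(0,2)$ of positive $a'$-content. So $\{W:\dim\pi_WA<s'\}$ has $t$-content at most $\varepsilon$ for every $\varepsilon>0$, and hence dimension at most $t$. Let $s'\uparrow s$ along a sequence, and then let $t\downarrow S(a,s)$. $\square$

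## 7. Proof of Theorem C

Write $A^{(\rho)}$ for the closed $\rho$-neighbourhood of $A$. We use two elementary facts.

- If $A\subset\mathbb R^d$ is bounded and $0<s\le d$, then $\mathcal H^s_\infty(A^{(\rho)})$ is comparable to the infimum of $\sum r_i^s$ over covers of $A$ by balls of radii $r_i\ge\rho$. This holds because covering a full dyadic cube by smaller ones never lowers the cost.
- Hausdorff content is upper semicontinuous on compact sets in the Hausdorff metric, because it can be computed using open covers.

**Upper bound.** Let $\operatorname{Dim}E=a$, and take $t,s',a'$ as in Proposition 6.1. Put
$$A_N=2^{-N}(E\cap\mathcal S_N)^{(1)},\qquad w_N=\mathcal H_\infty^{a'}(A_N),\qquad c_N(W)=\mathcal H_\infty^{s'}(\pi_WA_N).$$
Then $\sum w_N=\infty$, and each $c_N$ is Borel. Since $\pi_W(E\cap\mathcal S_N)\subset B(0,2^N)$,
$$c_N(W)\lesssim\sum_{i\le N}2^{-(N-i)s'}\nu_i^{s'}(\pi_WE).$$
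Thus $\operatorname{Dim}\pi_WE<s'$ implies $\sum_Nc_N(W)<\infty$.

Suppose that, for some $L$, the Borel set $\{W:\sum_Nc_N(W)\le L\}$ has dimension greater than $t$. It then carries a probability measure $\lambda\lesssim\mathcal H_\infty^t$. Proposition 6.1, with $\varepsilon$ small, gives $c>0$ such that $\lambda\{c_N\ge cw_N\}\ge1/2$ for every $N$. Hence
$$L\ge\int\sum_Nc_N\,d\lambda\ge\frac c2\sum_Nw_N=\infty,$$
a contradiction. Let $L\to\infty$, $s'\uparrow s$ and $t\downarrow S(a,s)$.

**Sharpness.** We may assume $S(a,s)>0$. Fix $0<t<S(a,s)$. By the lower bound in [C+], there is an analytic set $A$ with $\dim A=a$ and $\dim\{W:\dim\pi_WA<s\}>t$. Choose compact sets $A_i\subset A$ with $\dim A_i\to a$. For some $0<s'<s$, the Borel set
$$\mathcal W=\{W:\mathcal H_\infty^{s'}(\pi_WA_i)=0\text{ for all }i\}$$
has dimension greater than $t$.

Take a probability measure $\lambda\lesssim\mathcal H_\infty^t$ on $\mathcal W$. By restricting it, arrange that $|\pi_We|\ge1/2$ on its support, for a fixed unit vector $e$. Apply homotheties to place each $A_i$ in $B(e,1/4)$. This does not change $\mathcal W$.

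Let $K_1,K_2,\dots$ be a sequence in which each $A_i$ occurs infinitely often. By upper semicontinuity and dominated convergence, we can choose a rapidly increasing sequence $N_l$ such that
$$\int\mathcal H_\infty^{s'}\big(\pi_WK_l^{(2^{-N_l})}\big)\,d\lambda(W)\le2^{-l},\qquad\mathcal H_\infty^{a+1/l}\big(K_l^{(2^{-N_l})}\big)\le2^{-l}.$$

Put $E=\bigcup_l2^{N_l}K_l$. The $l$-th piece lies in shells of index $N_l+O(1)$, and so does its projection for each $W\in\operatorname{spt}\lambda$. The second inequality gives $\operatorname{Dim}E\le a$. Since every $A_i$ is repeated infinitely often, $\operatorname{Dim}E\ge a$.

The first inequality gives $\operatorname{Dim}\pi_WE\le s'<s$ for $\lambda$-almost every $W$. So the exceptional set of $E$ has dimension at least $t$. Let $t\uparrow S(a,s)$. $\square$
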